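\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\les}{\lesssim}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}

\begin{document}

\title[Unconditional GWP for DNLS]{Unconditional global well-posedness for the derivative nonlinear Schr\"odinger equation in $H^{\frac16}(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

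\subjclass[2020]{Primary 35Q55; Secondary 35A02, 37K10}
\keywords{Derivative nonlinear Schr\"odinger equation, unconditional uniqueness, Lax pair, convex integration}

\begin{abstract}
We show that distributional solutions of the derivative nonlinear Schr\"odinger equation are unique in $L^\infty_tH^{1/6}_x$, on the line and on the circle. This gives unconditional global well-posedness in $H^s(\R)$, for any mass, in the whole range $s\ge 1/6$ in which the nonlinearity is defined. In $C_tL^2_x\cap L^3_{\loc}$ we show that uniqueness fails for every initial datum, and we identify one local conservation law which selects the limit of smooth solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns rough solutions of the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{align}\label{eq:DNLS}
\begin{split}
i\p_tu+\p_x^2u&=i\p_x(|u|^2u),\qquad t\in\R,\ x\in\R,\\
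u(0,x)&=u_0(x).
\end{split}
\end{align}
The equation is a model for Alfv\'en waves \cite{Mj}. It is completely integrable \cite{KN}, and its scaling leaves the conserved mass $\int|u|^2dx$ unchanged.

Hayashi and Ozawa \cite{HO} obtained global $H^1$-solutions of mass less than $2\pi$. Takaoka \cite{Ta} extended the local theory to $H^{1/2}$, and the global theory below $2\pi$ reached the same regularity in \cite{CKSTT,MWX}. Wu \cite{Wu} raised the mass threshold to $4\pi$ in $H^1$, and Guo and Wu \cite{GW} did so in $H^{1/2}$. The threshold was removed in weighted spaces in \cite{JLPS}, and in $H^{1/2}$ by Bahouri and Perelman \cite{BP}. After the works \cite{KNV,HKV} in $H^{1/6}$, Harrop-Griffiths, Killip, Ntekoume and Vi\c san reached the critical space.

\begin{thmA}[\cite{HKNV}]
For every $s\ge0$, the flow of \eqref{eq:DNLS} on Schwartz data extends to a continuous map $(t,u_0)\mapsto S(t)u_0$ from $\R\times H^s(\R)$ to $H^s(\R)$. If $\mathcal Q$ is an $L^2$-precompact set of Schwartz functions and $T>0$, then
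\[
\sup_{u_0\in\mathcal Q}\ \sup_{\mu\in\R}\int_{-T}^T\big\|\sech^6(\tfrac{x-\mu}{99})\,S(t)u_0\big\|_{H^{1/2}}^2dt<\infty .
\]
\end{thmA}

Here the solution is unique as a limit of smooth solutions. One would like to know that the equation has no other solution of the same regularity, that is, that uniqueness is unconditional in the sense of Kato \cite{Kato}. The question makes sense exactly when $H^s\subset L^3_{\loc}$, which means $s\ge1/6$. It was answered by Win \cite{Win} for $s\ge1$, by Mosincat and Yoon \cite{MY} for $s>1/2$, and recently by Kishimoto \cite{Ki} for $s=1/2$. The paper \cite{Ki} treats both $\R$ and the circle, and points out the remaining gap $1/6\le s<1/2$.

Our first theorem closes this gap. By the symmetry $u\mapsto\bar u(-t,-x)$ it is enough to work on $I=[0,T]$, where $T>0$ is arbitrary. We write $\T=\R/\mathbb Z$.

\begin{thm}\label{thm:main}
On $\R$ and on $\T$, distributional solutions of \eqref{eq:DNLS} in $L^\infty(I;H^{1/6})$ are determined by their initial data. Consequently, \eqref{eq:DNLS} is unconditionally globally well-posed in $H^s(\R)$ for every $s\ge1/6$, with no restriction on the mass.
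\end{thm}

Below $H^{1/6}$ one can still ask whether $S(t)u_0$ is the only solution whose nonlinearity is locally integrable. Put $F(z)=|z|^2z$. We call $u$ a \emph{weak solution} if it satisfies the equation in $\mathcal D'((0,T)\times\R)$ and
\begin{equation}\label{eq:class}
u\in C(I;L^2(\R)),\qquad \sup_{\mu\in\R}\int_I\int_{\mu}^{\mu+1}|u|^3\,dx\,dt<\infty .
\end{equation}
The equation is in divergence form. So a weak solution has a continuous potential $w$, unique up to a constant, with
\begin{equation}\label{eq:w}
w_x=u,\qquad w_t=iu_x+F(u).
\end{equation}
For smooth solutions we have the conservation law
\begin{equation}\label{eq:CL}
\p_t\im(\bar wu)=\p_x\Big(\p_x\re(\bar wu)-2|u|^2+\im\big(\bar wF(u)\big)\Big).
\end{equation}
Both sides are well-defined distributions for every weak solution, and their difference does not depend on the constant in $w$. This one law characterizes the flow of Theorem A.

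\begin{thm}\label{thm:L2}
For every $u_0\in L^2(\R)$, $S(t)u_0$ is a weak solution. For any weak solution $u$ with $u(0)=u_0$, the following are equivalent:
\begin{enumerate}
\item[(a)] $u(t)=S(t)u_0$ for all $t\in I$;
\item[(b)] $u\in L^4_{\loc}((0,T)\times\R)$;
\item[(c)] \eqref{eq:CL} holds in the sense of distributions.
\end{enumerate}
\end{thm}

These conditions are not automatic. In fact, uniqueness among all weak solutions fails for every initial datum.

\begin{thm}\label{thm:non}
Let $u$ be a weak solution, let $\Omega\subset(0,T)\times\R$ be bounded and open, and let $\varphi\in C_c^\infty(\Omega)$ and $\delta>0$. There is a weak solution $\tilde u$, equal to $u$ outside $\Omega$, such that
\[
\sup_{t\in I}\norm{\tilde u(t)-u(t)-\varphi_x(t)}_{L^2}<\delta .
\]
In particular, every $u_0\in L^2(\R)$ is the initial value of infinitely many weak solutions, and the equation has nonzero compactly supported solutions in $C(\R;L^2)\cap L^3(\R^2)$.
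\end{thm}

Thus the exponent $4$ in (b) cannot be replaced by $3$. We do not know what happens for the exponents in between, nor whether the uniformity in $\mu$ in \eqref{eq:class} is needed for Theorem \ref{thm:L2}.

Let us describe the proofs. Existence and continuous dependence are quoted from Theorem A, which is not used in the uniqueness argument. In Section 2 we show that solutions in $L^\infty_tH^{1/6}_x$ belong to $L^4_{t,x}$. We use Strichartz estimates on short intervals, as in \cite{BGT,KT,Ki}, and reach the endpoint by adapting the intervals to the solution. In Section 3 we show that \eqref{eq:CL} makes the Lax pair solvable. For this we correct the mollified Lax pair by commutators like those of \cite{CET}. In Section 4 we prove that the quotient of the fundamental matrices of two solutions is a bounded entire function of the spectral parameter. This use of Liouville's theorem is classical in inverse spectral theory \cite{BC,Be}. For other uniqueness proofs based on a Lax pair, for equations of KdV type, see \cite{LY,CKV,Ou}.

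Theorem \ref{thm:non} is proved in Section 5 by convex integration \cite{DS,BV}, with concentrated moving building blocks (compare \cite{BCK}). Non-uniqueness for other dispersive equations was obtained in \cite{Ch,GMPR,Pe}, where the nonlinearity is interpreted in a generalized sense. Here it is a locally integrable function.

\section{A priori estimate}

In Sections 2--4 we write $F=F(u)$, and implicit constants may depend on $u$ and $T$.

\begin{lem}\label{lem:L4}
Let $\M=\R$ or $\T$, and let $u\in L^\infty(I;H^{1/6}(\M))$ be a distributional solution. Then $u\in C(I;L^2(\M))\cap L^4(I\times\M)$.
\end{lem}

\begin{proof}
By Sobolev embedding $F\in L^\infty_tL^1_x$, so $u_t\in L^\infty_tH^{-2}_x$. After a modification on a null set of times, interpolation gives $u\in C(I;L^2)$.

In this proof $\norm{\cdot}_p$ is the norm of $L^p(I\times\M)$, and $K,M,N$ run over $1,2,4,\dots$. Let $P_{\le N}$ be the usual smooth projection to $|\xi|\le 2N$, put $P_{\le 1/2}=0$, and let $P_N=P_{\le N}-P_{\le N/2}$. Set
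\[
a_N=N^{-\frac1{18}}\norm{P_Nu}_6,\qquad b_N=N^{\frac1{18}}\norm{P_NF}_{6/5},\qquad c_N=N^{\frac16}\norm{P_Nu}_2 .
\]
Then $(c_N)\in\ell^2$. We will show that $(a_N)\in\ell^6$.

On an interval $J\subset I$ of length at most $1/N$, the Strichartz estimate gives
\[
\norm{P_Nu}_{L^6(J\times\M)}\les N^{-\frac16}+N\norm{P_NF}_{L^{6/5}(J\times\M)}.
\]
This holds on $\T$ as well, because the kernel of $e^{it\p_x^2}P_{\le 2N}$ is $O(|t|^{-1/2})$ for $|t|\le1/N$; see \cite{BGT}. We divide $I$ into $O\big(N+(N^{7/6}\norm{P_NF}_{6/5})^{6/5}\big)$ such intervals, on each of which the second term is at most $N^{-1/6}$. Summing sixth powers, we get
\begin{equation}\label{eq:ab}
a_N^6\les N^{-\frac13}+b_N^{6/5}.
\end{equation}
Let $D_M=F(P_{\le M}u)-F(P_{\le M/2}u)$. Then
\begin{equation}\label{eq:tel}
P_NF=\sum_{M\ge N/16}P_ND_M,\qquad |D_M|\les|P_Mu|\Big(\sum_{K\le M}|P_Ku|\Big)^2 .
\end{equation}

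We first derive a rough bound. Bernstein's inequality gives $b_N\les N^{2/9}$, so $a_N\les N^{2/45}$ by \eqref{eq:ab}, and $\norm{P_Nu}_4\le c_N^{1/4}a_N^{3/4}\les N^{1/30}$. Hence
$\norm{D_M}_{L^2_tL^1_x}\les M^{-1/6}M^{1/15}$. By \eqref{eq:tel} and Bernstein's inequality, $\norm{P_NF}_{6/5}\les N^{1/15}$, and \eqref{eq:ab} now gives $a_N\les N^{11/450}$. Therefore
\[
Y(\beta):=\norm{N^{-\beta}a_N}_{\ell^6}
\]
is finite for $\beta=1/40$.

Now let $0<\beta\le1/40$, and write $\sum_{K\le M}\norm{P_Ku}_6=M^{\frac1{18}+\beta}d_M$. By Young's inequality $\norm{d_M}_{\ell^6}\les Y(\beta)$. By \eqref{eq:tel} and H\"older's inequality,
\[
N^{-2\beta}b_N\les\sum_{M\ge N/16}(N/M)^{\frac1{18}-2\beta}c_Md_M^2 .
\]
Since $\frac1{18}-2\beta\ge\frac1{180}$, the left side has $\ell^{6/5}$-norm $O(Y(\beta)^2)$. So \eqref{eq:ab} yields
\[
Y(2\beta/5)\le C\big(1+Y(\beta)^{2/5}\big)
\]
with $C$ independent of $\beta$. It follows that $Y((2/5)^k/40)$ is bounded in $k$. By monotone convergence, $Y(0)<\infty$.

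We conclude that $f=\sup_NN^{1/6}|P_Nu|$ belongs to $L^2$ and $g=\sup_NN^{-1/18}|P_Nu|$ belongs to $L^6$. Almost everywhere,
\[
|u|\le\sum_N\min\big(N^{-\frac16}f,N^{\frac1{18}}g\big)\les f^{\frac14}g^{\frac34}.
\]
Thus $\norm{u}_4^4\les\norm f_2\norm g_6^3<\infty$.
\end{proof}

\section{Lax pair for weak solutions}

In this section $u$ is either a weak solution, or a distributional solution in $C(I;L^2(\T))\cap L^3(I\times\T)$ regarded as a periodic function on the line. In both cases $w$ is defined by \eqref{eq:w}.

Fix $0\le\eta\in C_c^\infty(-1,1)$ with $\int\eta=1$. Let $\eta_n(x)=n\eta(nx)$, and write $u_n,w_n,F_n$ for the convolutions of $u,w,F$ with $\eta_n$ in $x$. The functions $u_n,w_n$ are smooth in $x$ and absolutely continuous in $t$, and $\p_tw_n=i\p_xu_n+F_n$. From
\[
\p_t\im(\bar w_nu_n)-\p_x\im(\bar w_n\p_tw_n)=-2\im(\bar u_n\p_tw_n)
\]
we obtain
\begin{equation}\label{eq:CLn}
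\p_t\im(\bar w_nu_n)-\p_x\big(\p_x\re(\bar w_nu_n)-2|u_n|^2+\im(\bar w_nF_n)\big)=-2\im(\bar u_nF_n).
\end{equation}

\begin{lem}\label{lem:CL}
If $u\in L^4_{\loc}((0,T)\times\R)$, then \eqref{eq:CL} holds.
\end{lem}

\begin{proof}
We have $u_n\to u$ in $L^4_{\loc}$ and $F_n\to F$ in $L^{4/3}_{\loc}$. Since $\im(\bar uF)=0$, it suffices to let $n\to\infty$ in \eqref{eq:CLn}.
\end{proof}

From now on, local spaces refer to $I\times\R$, endpoints of $I$ included. Put
\[
X=C(I;H^1_{\loc}(\R)),\qquad X'=L^1(I;H^{-1}_{\loc}(\R)).
\]
Then $L^1_{\loc}\subset X'$, and multiplication is continuous from $X'\times X$ to $X'$. For $\zeta\in\C$ let $\la=\zeta^2$, and let
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
Q(f)=\begin{pmatrix}0&f\\\bar f&0\end{pmatrix}.
\]
The Lax pair of Kaup and Newell \cite{KN} is
\begin{equation}\label{eq:Lax}
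\psi_x=U\psi,\qquad\psi_t=V\psi,
\end{equation}
where
\[
U=-i\la\sigma_3+\zeta Q(u),\qquad V=-i\la(2\la+|u|^2)\sigma_3+\zeta Q(iu_x+F)+2\la\zeta Q(u).
\]
Since $V\in X'$, the system makes sense for $\psi\in X$.

If one simply mollifies $u$ and $F$, the compatibility condition for \eqref{eq:Lax} acquires the error $\im(\bar u_nF_n)$, which the $L^3$-norm does not control. We remove it as follows. Let $B_n(f,g)=(\eta_n*f)(\eta_n*g)-\eta_n*(fg)$, and define the real functions
\[
\alpha_n=\im B_n(\bar w,u),\qquad
\beta_n=\p_x\re B_n(\bar w,u)-2B_n(\bar u,u)+\im B_n(\bar w,F).
\]
With $Z_n=Q(i\p_xu_n+F_n)+2\la Q(u_n)$, set
\[
U_n=-i\la(1+\alpha_n)\sigma_3+\zeta Q(u_n),\qquad
V_n=-i\la(2\la+|u_n|^2+\beta_n)\sigma_3+\zeta Z_n .
\]

\begin{lem}\label{lem:curv}
Assume \eqref{eq:CL}. Then, uniformly for bounded $\zeta$, we have $U_n\to U$ in $C(I;L^2_{\loc})$, $V_n\to V$ in $X'$, and
\[
K_n:=\p_tU_n-\p_xV_n+[U_n,V_n]\to0\quad\text{in }L^1_{\loc}.
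\]
\end{lem}

\begin{proof}
Subtracting the mollification of \eqref{eq:CL} from \eqref{eq:CLn}, we get
\begin{equation}\label{eq:alpha}
\p_t\alpha_n-\p_x\beta_n+2\im(\bar u_nF_n)=0 .
\end{equation}
We use the identities
\[
[Q(f),Q(g)]=-2i\im(\bar fg)\sigma_3,\qquad [i\sigma_3,Q(f)]=2i\sigma_3Q(f)=2Q(if).
\]
The diagonal part of $K_n$ is $-i\la\sigma_3$ times the left side of \eqref{eq:alpha}, so it vanishes. Since $\p_tu_n=\p_x(i\p_xu_n+F_n)$, the off-diagonal part gives
\begin{equation}\label{eq:Kn}
K_n=-2i\la\zeta\sigma_3\Big(Q\big(F_n-F(u_n)\big)+\alpha_nZ_n-\beta_nQ(u_n)\Big).
\end{equation}

To estimate $\alpha_n$ and $\beta_n$ we write
\begin{equation}\label{eq:B}
B_n(f,g)(x)=-\frac12\iint\eta_n(x-y)\eta_n(x-y')\big(f(y)-f(y')\big)\big(g(y)-g(y')\big)\,dy\,dy'.
\end{equation}
As $u(I)$ is compact in $L^2$, we have $\omega_n:=\sup_{t,x}\norm{u(t)}_{L^2(x-1/n,x+1/n)}\to0$. Moreover $\eta_n*|u|\les n^{1/2}\omega_n$, and the increments of $w$ in \eqref{eq:B} are $O(n^{-1/2}\omega_n)$. Hence
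\begin{equation}\label{eq:B1}
|\alpha_n|\les\omega_n^2,\qquad (1+|u_n|)\,|B_n(\bar w,F)|\les\omega_n\,(\eta_n*|F|).
\end{equation}
In $L^3_{\loc}$, the spatial increments of $w$ over distances at most $2/n$ are $O(1/n)$, and those of $u$ are $o(1)$. A derivative of \eqref{eq:B} falls on $\eta_n$ and costs a factor $n$. Therefore
\begin{equation}\label{eq:B2}
n|B_n(\bar w,u)|+|\p_xB_n(\bar w,u)|+|B_n(\bar u,u)|\to0\quad\text{in }L^{3/2}_{\loc}.
\end{equation}
In particular $\alpha_n\to0$ uniformly and $\beta_n\to0$ in $L^1_{\loc}$, which gives the convergence of $U_n$ and $V_n$. Finally, $F_n$ and $F(u_n)$ tend to $F$ in $L^1_{\loc}$, while $u_n$ and $n^{-1}\p_xu_n$ are bounded in $L^3_{\loc}$. By \eqref{eq:B1} and \eqref{eq:B2}, each term of \eqref{eq:Kn} tends to zero in $L^1_{\loc}$.
\end{proof}

\begin{lem}\label{lem:Phi}
Every vector solution $\psi\in X$ of \eqref{eq:Lax} satisfies
\begin{equation}\label{eq:growth}
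|\psi(t,x)|\le e^{C(1+|\zeta|)^7}|\psi(0,x)|,
\end{equation}
with $C$ independent of $t,x,\zeta$. If \eqref{eq:CL} holds, then \eqref{eq:Lax} has a matrix solution $\Phi\in X$ with $\Phi(0,0)=\Id$ and $\det\Phi=1$. For fixed $(t,x)$ it is entire in $\zeta$, equals $\Id$ at $\zeta=0$, and satisfies
\begin{equation}\label{eq:sym}
\Phi(t,x;\bar\zeta)=\sigma_1\overline{\Phi(t,x;\zeta)}\sigma_1 .
\end{equation}
\end{lem}

\begin{proof}
Let $R\ge1$ and $|\zeta|\le R$. Let $M(t;x,y)$ solve $\p_xM=UM$ with $M(t;y,y)=\Id$. If $\delta=cR^{-2}$ and $c=c(u)$ is small, then $\int_{\mu-\delta}^{\mu+\delta}|U|\,dx\le1/4$ for all $t$ and $\mu$. So $|M(t;x,\mu)-\Id|<1/2$ for $|x-\mu|\le\delta$. Fix $\mu$ and set
\[
\chi(x)=\tfrac1\delta\eta(\tfrac{x-\mu}\delta),\qquad
G(t,x)=M(t;x,\mu)\Big(\int\chi(y)M(t;y,\mu)\,dy\Big)^{-1}.
\]
Let $A(t)=\int V\chi G\,dx$, understood as the pairing of $H^{-1}$ with $H^1$. Since $G_x=UG$, we have $\norm{\chi G(t)}_{H^1}\les R^3$. Also, by \eqref{eq:class}, the norm of $V$ in $L^1(I;H^{-1}(\mu-1,\mu+1))$ is $O(R^4)$. Thus $\norm A_{L^1(I)}\les R^7$, uniformly in $\mu$.

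If $\psi\in X$ solves \eqref{eq:Lax} and $Y=\int\chi\psi\,dx$, then $\psi=GY$ and $Y'=AY$. Since $G(t,\mu)$ and its inverse are bounded, Gronwall's inequality gives \eqref{eq:growth} at $x=\mu$.

Now assume \eqref{eq:CL} and take $\mu=0$. For large $n$ define $M_n,G_n$ as above, with $U_n$ in place of $U$. By Lemma \ref{lem:curv}, $M_n\to M$ locally uniformly and $G_n\to G$ in $X$. Define $\Phi_n$ by
\[
\Phi_n(0,0)=\Id,\qquad\p_t\Phi_n(t,0)=V_n(t,0)\Phi_n(t,0),\qquad\Phi_n(t,x)=M_n(t;x,0)\Phi_n(t,0).
\]
The function $D=\p_t\Phi_n-V_n\Phi_n$ vanishes at $x=0$ and solves $D_x=U_nD+K_n\Phi_n$. Hence $D=H_n\Phi_n$, where
\[
H_n(t,x)=\int_0^xM_n(t;x,y)K_n(t,y)M_n(t;y,x)\,dy\to0\quad\text{in }L^1(I;L^\infty_{\loc}).
\]
So $Y_n=\int\chi\Phi_n\,dx$ solves $Y_n'=A_nY_n$, with
\[
A_n=\int(V_n+H_n)\chi G_n\,dx\to A\quad\text{in }L^1(I).
\]
As $Y_n(0)$ converges, $Y_n$ converges uniformly on $I$. Therefore $\Phi_n=G_nY_n$ converges in $X$, uniformly for $|\zeta|\le R$, to a solution $\Phi$ of \eqref{eq:Lax}. The matrices $U_n,V_n$ are traceless polynomials in $\zeta$, vanish at $\zeta=0$, and have the symmetry \eqref{eq:sym}. So the remaining properties hold for $\Phi_n$, and they pass to the limit.
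\end{proof}

\section{Proof of the uniqueness theorems}

We call $u$ \emph{admissible} if it is either a weak solution satisfying \eqref{eq:CL}, or a distributional solution in $C(I;L^2(\T))\cap L^4(I\times\T)$. By Lemmas \ref{lem:CL} and \ref{lem:Phi}, the matrix $\Phi$ exists in both cases. In this section $\norm\cdot_p$ is the norm of $L^p(\R)$ or $L^p(\T)$, respectively.

Fix a ray $\Gamma$ from the origin of the $\zeta$-plane on which $\kappa:=\im\la>0$. Implicit constants may depend on $\Gamma$, so $\kappa\sim|\la|$. Put $g=|\zeta|\,e^{-2\kappa|\cdot|}*|u|$. Then
\[
\sup_{t,x}g\les\sup_{t,x}\norm{u(t)}_{L^2(x,x+1/\kappa)}\to0\quad\text{as }\zeta\to\infty\text{ in }\Gamma .
\]
Take $\zeta\in\Gamma$ so large that $g\le1/4$. By contraction in the unit ball of the bounded continuous functions on $I\times\R$, we can solve
\begin{equation}\label{eq:r}
r=\zeta\int_{-\infty}^xe^{2i\la(x-y)}(\bar u-ur^2)\,dy,\qquad
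\tilde r=-\zeta\int_x^\infty e^{2i\la(y-x)}(u-\bar u\tilde r^2)\,dy .
\end{equation}
The solutions belong to $X$ and are periodic if $u$ is. They satisfy
\begin{equation}\label{eq:rbd}
|r|,|\tilde r|\le2g\le\tfrac12,\qquad\norm{\zeta r(t)}_p+\norm{\zeta\tilde r(t)}_p\les\norm{u(t)}_p\quad(p=2,4),
\end{equation}
the last bound by Young's inequality. We have the Riccati equations
\begin{equation}\label{eq:Ric}
r_x=2i\la r+\zeta(\bar u-ur^2),\qquad\tilde r_x=-2i\la\tilde r+\zeta(u-\bar u\tilde r^2).
\end{equation}
Thus, for each $t$,
\[
\psi^-=\exp\Big(-i\la x+\zeta\int_0^xur\,dy\Big)\binom1r,\qquad
\psi^+=\exp\Big(i\la x+\zeta\int_0^x\bar u\tilde r\,dy\Big)\binom{\tilde r}1
\]
solve $\psi_x=U\psi$. The next lemma describes how they evolve.

\begin{lem}\label{lem:Jost}
Let $u$ be admissible. For large $\zeta\in\Gamma$,
\begin{equation}\label{eq:Jost}
\Phi(t,x)\binom1{r(0,0)}=e^{\ell(t,x)}\binom1{r(t,x)},\qquad
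\Phi(t,x)\binom{\tilde r(0,0)}1\in\C\binom{\tilde r(t,x)}1 .
\end{equation}
For fixed $(t,x)$ we have $\ell=\ell_0+O(1)$ as $\zeta\to\infty$ in $\Gamma$, where $\ell_0$ depends only on $t,x,\zeta$ and $u(0)$.
\end{lem}

\begin{proof}
Let $\psi=\Phi\,\psi^-(0,0)$. It solves \eqref{eq:Lax}, never vanishes, and equals $\psi^-$ at $t=0$.

\emph{The line.} By \eqref{eq:rbd}, $\norm{\zeta ur}_1\les1$. So by \eqref{eq:growth} the vector $m=e^{i\la x+2i\la^2t}\psi$ is bounded on $I\times\R$, for fixed $\zeta$. The determinant $\det(\psi,\psi^-)$ is independent of $x$ and is $O(e^{2\kappa x})$, so it vanishes. The same argument at $+\infty$, applied to $\psi^+$, gives the second relation in \eqref{eq:Jost}. We can now write
\[
m=c(t)\exp\Big(\zeta\int_{-\infty}^xur\,dy\Big)\binom1r .
\]
By \eqref{eq:Lax},
\[
\p_tm_1=-i\la|u|^2m_1+\zeta(iu_x+2\la u+F)m_2,\qquad \p_xm_2=2i\la m_2+\zeta\bar um_1 .
\]
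Test the first equation against $\eta(x-\mu)$, integrate by parts in the term containing $u_x$, and let $\mu\to-\infty$. This gives
\[
|c(t)-c(0)|\le C_\zeta\limsup_{\mu\to-\infty}\int_I\int_{\mu-1}^{\mu+1}\big(|u|+|u|^2+|u|^3|r|\big)\,dx\,dt .
\]
The right side is zero by \eqref{eq:class}, because $g(t,x)\to0$ as $|x|\to\infty$, uniformly in $t$. Hence $c(t)=c(0)$. Since $m_1(0,0)=1$, the lemma holds with $\ell_0=-i\la x-2i\la^2t$.

\emph{The circle.} Put $p(t)=\zeta\int_0^1ur\,dx$, so that $p=O(1)$. At each time, $\psi^-$ and $\psi^+$ form a basis of Floquet solutions, with multipliers $e^{-i\la+p(t)}$ and $e^{i\la+O(1)}$. For large $\zeta$, the first has modulus greater than $1$ and the second has modulus less than $1$. The function $\psi(t,x+1)-e^{-i\la+p(0)}\psi(t,x)$ solves \eqref{eq:Lax} and vanishes at $t=0$. By \eqref{eq:growth} it vanishes identically. Hence $\psi(t,\cdot)$ is a multiple of $\psi^-(t,\cdot)$, and $p(t)=p(0)$ by continuity. The same argument applies to $\psi^+$. This proves \eqref{eq:Jost}, with $\ell\in X$ and $\ell(0,0)=0$.

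As $\zeta\to\infty$ in $\Gamma$, the kernel $-2i\la e^{2i\la y}\mathbf 1_{y>0}$ is an approximate identity, and $r\to0$ uniformly. So \eqref{eq:r} shows that $\zeta r\to\frac i2\bar u$ in $L^2(\T)$ and $p(t)\to\frac i2\norm{u(t)}_2^2$. Thus the mass is conserved as well.

By \eqref{eq:Lax} and the chain rule,
\[
\ell_x=-i\la+\zeta ur,\qquad\ell_t=-2i\la^2-i\la|u|^2+\zeta(iu_x+2\la u+F)r .
\]
The chain rule in $t$ is justified by mollifying in time, since $\psi\in X$ and $\psi_t\in X'$. We integrate the second equation over a period, move the derivative from $u$ to $r$, and use \eqref{eq:Ric}. The result is
\[
\frac d{dt}\int_0^1\ell\,dx=\nu+\int_0^1\big(i\la u^2r^2+\zeta Fr\big)\,dx,\qquad
\nu:=-2i\la^2-2i\la\norm{u(0)}_2^2+4\la p(0).
\]
By \eqref{eq:rbd} the last integral is $O(\norm{u(t)}_4^4)$, which is integrable in $t$. Also $\norm{\ell_x+i\la}_1\les1$. So the lemma holds with $\ell_0=-i\la x+\nu t$.
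\end{proof}

\begin{lem}\label{lem:uniq}
Two admissible solutions $u_1,u_2$, both on $\R$ or both on $\T$, coincide if $u_1(0)=u_2(0)$.
\end{lem}

\begin{proof}
We use the subscript $j$ for the objects attached to $u_j$. Fix $(t,x)$ and consider the entire function
\[
\Pi(\zeta)=\Phi_1(t,x;\zeta)\Phi_2(t,x;\zeta)^{-1}.
\]
We have $\Phi_1(0,x)=\Phi_2(0,x)$. The matrices $\Phi_j(t,x)\Phi_j(0,x)^{-1}$ have determinant $1$ and are bounded by \eqref{eq:growth}. Hence $\Pi$ has order at most $7$.

Let $\Gamma$ be a ray as above. By Lemma \ref{lem:Jost}, for large $\zeta\in\Gamma$,
\[
\Pi\begin{pmatrix}1&\tilde r_2\\r_2&1\end{pmatrix}
=\begin{pmatrix}1&\tilde r_1\\r_1&1\end{pmatrix}\begin{pmatrix}e^{\ell_1-\ell_2}&0\\0&d\end{pmatrix},
\qquad\ell_1-\ell_2=O(1),
\]
for some $d=d(\zeta)$. Taking determinants and using $|r_j|,|\tilde r_j|\le1/2$, we find $d=O(1)$. So $\Pi$ is bounded on $\Gamma$. By \eqref{eq:sym} it is bounded on the conjugate ray too, and hence on every ray from the origin outside the coordinate axes. Choose finitely many such rays, with consecutive angles less than $\pi/7$. The Phragm\'en--Lindel\"of principle shows that $\Pi$ is bounded on $\C$. Thus $\Pi\equiv\Pi(0)=\Id$.

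We have shown that $\Phi_1=\Phi_2$. Differentiating in $x$ gives $U_1=U_2$, that is, $u_1=u_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Choose Schwartz functions $u_0^k\to u_0$ in $L^2$. By Theorem A, $S(t)u_0^k\to S(t)u_0$ in $C(I;L^2)$. By the estimate in Theorem A and the inequality $\norm f_4^4\les\norm f_2^2\norm f_{H^{1/2}}^2$, these solutions are bounded in $L^4(I\times(\mu,\mu+1))$, uniformly in $k$ and $\mu$. So $S(t)u_0$ obeys the same bound, and the convergence holds in $L^3_{\loc}$. Hence $S(t)u_0$ is a weak solution, and (a) implies (b). By Lemma \ref{lem:CL}, (b) implies (c). If (c) holds, then $u$ and $S(t)u_0$ are both admissible, and Lemma \ref{lem:uniq} gives (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:L4} and \ref{lem:CL}, every distributional solution in $L^\infty(I;H^{1/6})$ is admissible. Uniqueness follows from Lemma \ref{lem:uniq}. For $u_0\in H^s(\R)$ with $s\ge1/6$, the solution $S(t)u_0$ belongs to $C(\R;H^s)$ and depends continuously on $u_0$, by Theorem A.
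\end{proof}

\section{Proof of the non-uniqueness theorem}

We work with potentials. Put
\[
\cL=\p_t-i\p_x^2,\qquad\cE(W)=\cL W-F(W_x),
\]
so that \eqref{eq:w} reads $\cE(w)=0$. In this section the constants in $C$, $\les$ and $O(\cdot)$ are absolute unless we say otherwise.

The building block is an approximate solution of small mass which joins two different constants. The point is that its error is small compared with the jump.

\begin{lem}\label{lem:front}
Let $0<\e<1$ and $q=\e^3$. There is a bounded $W\in C^\infty(\R^2)$ such that $W=q$ for $x-2t\le-2\e^{-2}$, $W=0$ for $x-2t\ge2\e^{-2}$, and for every $t$,
\begin{equation}\label{eq:front}
\norm{W_x(t)}_{L^2}^2\les\e,\qquad\norm{W_x(t)}_{L^3}^3\les\e^{-6}q,\qquad\norm{\cE(W)(t)}_{L^1}\les\e q .
\end{equation}
\end{lem}

\begin{proof}
We first solve approximately the equation in which $|W_x|^2$ is increased by a term $2b^2$. Then we produce this term by adding a fast wave.

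\emph{The slow part.} Choose real functions $a\in C_c^\infty(-1,1)$ and $\tilde a\in C_c^\infty(-2,2)$, with $\int a=4$ and $\tilde a=1$ on $[-1,1]$. Let $y=\e^2(x-2t)$ and $\theta=x-(1-\e^3)t$, and define
\[
Z=-i\e^2a(y)e^{i\theta}-\frac i4\e^5a(y)e^{2i\theta}+\frac{\e^3}4\int_y^\infty a,\qquad
b=\e^{3/2}\tilde a(y)\cos\frac\theta2 .
\]
Then $Z=q$ for $y\le-1$, $Z=0$ for $y\ge1$, and $v:=Z_x=\e^2ae^{i\theta}+O(\e^4)$. From
\[
\cL\big(a(y)e^{ik\theta}\big)=\big(i(k^2-k+k\e^3)a+2(k-1)\e^2a'-i\e^4a''\big)e^{ik\theta}
\]
we get
\[
\cL Z=\e^5a\big(e^{i\theta}+\tfrac12e^{2i\theta}+\tfrac12\big)+O(\e^6)=\e^5a(1+\cos\theta)e^{i\theta}+O(\e^6).
\]
Since $F(v)=O(\e^6)$, this means that
\begin{equation}\label{eq:Z}
\cE(Z)=2b^2v+O(\e^6).
\end{equation}

\emph{The fast part.} Let $h$ be a smooth real $1$-periodic function with
\[
\int_0^1h^2=1,\qquad\int_0^1|h|\les\e^5,\qquad\int_0^1|h|^3\les\e^{-5}.
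\]
A periodized bump of width $\e^{10}$ has these properties. Let $H$ be a periodic primitive of $h^2-1$. For a large $N$, we evaluate $h$ and $H$ at $x-2Nt$, and put
\[
\Theta=Nx-N^2t,\qquad\phi(t,x)=\frac12\int_{-\infty}^xb(t,x')^2\,dx',\qquad B=bh\,e^{ih^2\phi}.
\]
We define
\[
W=Z+\frac{B}{iN}e^{i\Theta}-\frac{b^2vH}N+\frac{B^2\bar v}{2iN^2}e^{2i\Theta}.
\]
The new terms vanish for $|y|\ge2$, so $W$ has the required values there.

Below, $O_\e$ denotes bounds which depend on $\e$ but are uniform in $t,x,N$. The $x$-derivatives of $B$ are $O_\e(1)$, and $B_t=O_\e(N)$. Since $\p_t+2N\p_x$ annihilates $h$,
\[
(\p_t+2N\p_x)B=iNF(B)+2Nb_xh\,e^{ih^2\phi}+O_\e(1).
\]
We also have $\cL(fe^{ik\Theta})=\big(i(k^2-k)N^2f+f_t+2kNf_x-if_{xx}\big)e^{ik\Theta}$. Therefore
\[
\cL W=\cL Z+\big(F(B)-2ib_xh\,e^{ih^2\phi}\big)e^{i\Theta}+2b^2v(h^2-1)+B^2\bar ve^{2i\Theta}+O_\e(N^{-1}).
\]
On the other hand, $W_x=v+Be^{i\Theta}+O_\e(N^{-1})$, and so
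\[
F(W_x)=F(v)+F(B)e^{i\Theta}+2b^2h^2v+B^2\bar ve^{2i\Theta}+O(|v|^2|B|)+O_\e(N^{-1}).
\]
We subtract, use \eqref{eq:Z}, and fix $N$ large depending on $\e$. This gives
\[
|\cE(W)|\les\e^6+\e^{3/2}|h|,\qquad|W_x|\les\e^2+\e^{3/2}|h| .
\]
For each $t$, both $\cE(W)$ and $W_x$ are supported in an interval of length $4\e^{-2}$. So the three quantities in \eqref{eq:front} are $O(\e)$, $O(\e^{-5/2})$ and $O(\e^4)$, respectively.
\end{proof}

When a rescaled copy of $W$ crosses a region, it raises the potential there by a small constant. Many such crossings imitate a given source term.

\begin{lem}\label{lem:step}
Let $\Omega\subset(0,T)\times\R$ be bounded and open, let $E\in L^1(\Omega)$ be nonzero, and let $0<\e<1$. There are $z_k\in C_c^\infty(\Omega)$ such that $\p_xz_k\to0$ in $L^2(\Omega)$ and, for all large $k$,
\[
\norm{\p_xz_k}_{L^\infty_tL^2_x}^2\les\e,\qquad
\norm{\p_xz_k}_{L^3}^3\les\e^{-6}\norm E_{L^1},\qquad
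\norm{\cE(z_k)+E}_{L^1}\les\e\norm E_{L^1}.
\]
\end{lem}

\begin{proof}
Changing $E$ by at most $\e\norm E_{L^1}$ in $L^1$, we may assume that $E=\sum_{j=1}^J\gamma_j\mathbf 1_{R_j}$, where $\gamma_j\ne0$ and the $R_j\subset\Omega$ are disjoint open rectangles. Choose $\chi_j\in C_c^\infty(R_j)$ with $0\le\chi_j\le1$ and
\begin{equation}\label{eq:chi}
\iint_{R_j}(1-\chi_j)\le\e^7|R_j| .
\end{equation}
In this proof $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$, with all other data fixed.

Let $W$ be given by Lemma \ref{lem:front}. Put $K_j=(qk/|\gamma_j|)^2$ and $t_{j,l}=(l+j/J)/k$, and define
\[
W^{j,l}(t,x)=\frac{\gamma_j}{|\gamma_j|}K_j^{-1/2}W\big(K_j^2(t-t_{j,l}),K_jx\big),\qquad
\Lambda_j=\sum_{l\ge0}W^{j,l}-\gamma_jt .
\]
On $\Omega$, the function $W^{j,l}$ passes from $0$ to $\gamma_j/k$ during a time window $|t-t_{j,l}|=O(k^{-2})$. For large $k$ these windows are pairwise disjoint, and $O(k)$ of them meet $\Omega$. Hence, on $\Omega$,
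\begin{equation}\label{eq:Lam}
\Lambda_j=O(k^{-1}),\qquad\cE(\Lambda_j)+\gamma_j=\sum_l\cE(W^{j,l}).
\end{equation}
The rescaling preserves the $L^2_x$-norm of $W_x$, so $\norm{\p_x\Lambda_j}^2_{L^2(\Omega)}=O(k^{-1})$. We set
\[
z_k=\sum_j\chi_j\Lambda_j .
\]
Then $\p_xz_k=\sum_j\chi_j\p_x\Lambda_j+O(k^{-1})$ tends to zero in $L^2(\Omega)$. At each time at most one window is active, which gives the $L^\infty_tL^2_x$ bound.

Next, let $f\ge0$ be supported in $|x-2t|\le2\e^{-2}$, with $\sup_t\norm{f(t)}_{L^1}\le Aq$. We claim that, for $0\le\rho\in C_c(\Omega)$,
\begin{equation}\label{eq:equi}
\iint\rho\sum_lK_j^{3/2}f\big(K_j^2(t-t_{j,l}),K_jx\big)\,dx\,dt\le A|\gamma_j|\iint\rho+o(1).
\end{equation}
Indeed, on the support of the $l$-th term we have $t=t_{j,l}+O(k^{-2})$ and $x=\xi+O(k^{-2})$, where $\xi=2K_j(t-t_{j,l})$. Integrate first in $x$, and then change variables from $t$ to $\xi$. The $l$-th term is at most
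\[
\tfrac12AqK_j^{-1/2}\Big(\int\rho(t_{j,l},\xi)\,d\xi+o(1)\Big),
\]
uniformly in $l$. Since $qK_j^{-1/2}=|\gamma_j|/k$, the sum over the $O(k)$ relevant values of $l$ is a Riemann sum, and \eqref{eq:equi} follows.

Applying \eqref{eq:equi} to $f=|W_x|^3$ and to $f=|\cE(W)|$, we obtain
\begin{equation}\label{eq:two}
\begin{split}
\iint\rho\,|\p_x\Lambda_j|^3&\les\e^{-6}|\gamma_j|\iint\rho+o(1),\\
\iint\rho\,|\cE(\Lambda_j)+\gamma_j|&\les\e|\gamma_j|\iint\rho+o(1).
\end{split}
\end{equation}
The first inequality, with $\rho=\chi_j^3$, gives the $L^3$ bound. Finally, by \eqref{eq:Lam} and the $L^2$ bound for $\p_x\Lambda_j$, all terms of $\cE(\chi_j\Lambda_j)$ which contain a derivative of $\chi_j$ tend to zero in $L^1$. Up to these terms, $\cE(z_k)+E$ is equal on $R_j$ to
\[
\chi_j\big(\cE(\Lambda_j)+\gamma_j\big)+(\chi_j-\chi_j^3)F(\p_x\Lambda_j)+(1-\chi_j)\gamma_j .
\]
By \eqref{eq:two} and \eqref{eq:chi}, its $L^1(R_j)$-norm is at most $C\e|\gamma_j||R_j|+o(1)$. Summing over $j$ completes the proof.
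\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non}]
We construct $u^{(n)}\in u+C_c^\infty(\Omega)$ and $E_n\in L^1(\Omega)$, extended by zero, such that
\begin{equation}\label{eq:relax}
\cL u^{(n)}-\p_xF(u^{(n)})=\p_xE_n .
\end{equation}
We start from $u^{(0)}=u+\varphi_x$ and $E_0=\cL\varphi-F(u^{(0)})+F(u)$. Let $\e_n=2^{-n}\e_0$, with $\e_0$ small.

If $E_n=0$ we stop. Otherwise, apply Lemma \ref{lem:step} to $E_n$ and $\e_n$, write $v_k=\p_xz_k$, and put
\[
u^{(n+1)}=u^{(n)}+v_k,\qquad
E_{n+1}=E_n+\cE(z_k)-\big[F(u^{(n)}+v_k)-F(u^{(n)})-F(v_k)\big].
\]
Then \eqref{eq:relax} holds for $n+1$. The bracket is $O(|u^{(n)}|^2|v_k|+|u^{(n)}||v_k|^2)$. The sequence $v_k$ is bounded in $L^3$ and tends to zero in $L^2$. So $|v_k|\rightharpoonup0$ in $L^3$ and $|v_k|^2\rightharpoonup0$ in $L^{3/2}$. As $u^{(n)}\in L^3(\Omega)$, the bracket tends to zero in $L^1$. Fixing $k$ large, we get $\norm{E_{n+1}}_{L^1}\le C\e_n\norm{E_n}_{L^1}$ and
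\[
\norm{u^{(n+1)}-u^{(n)}}_{L^\infty_tL^2_x}^2\le C\e_n,\qquad
\norm{u^{(n+1)}-u^{(n)}}_{L^3}^3\le C\e_n^{-6}\norm{E_n}_{L^1}.
\]

If $C\e_0\le1$, then $\norm{E_n}_{L^1}\le2^{-n(n-1)/2}\norm{E_0}_{L^1}$. Hence $u^{(n)}-u$ converges in $C(I;L^2)\cap L^3(I\times\R)$. By \eqref{eq:relax}, $\tilde u=\lim u^{(n)}$ is a weak solution. It equals $u$ outside $\Omega$, and
\[
\norm{\tilde u-u^{(0)}}_{L^\infty_tL^2_x}\les\e_0^{1/2}.
\]
Taking $\e_0$ small proves the first assertion. The other two follow by taking $u=S(t)u_0$ or $u=0$, with $\overline\Omega\subset(0,T)\times\R$, and varying $\varphi$.
\end{proof}

\end{document}
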